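\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\tB}{\widetilde B}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{defi}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{constr}[thm]{Construction}

\begin{document}
\title{Leaf spaces of Poisson manifolds\\ of strong compact type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct families of closed simply connected symplectic manifolds whose periods are prescribed by regluing a Lagrangian torus fibration. With these we determine which integral affine orbifolds are leaf spaces of regular Poisson manifolds with source-proper Weinstein groupoid. In particular, every compact integral affine orbifold is the leaf space of a Poisson manifold of strong compact type.
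\end{abstract}

\section{Introduction}

Poisson manifolds of compact types play the role in Poisson geometry that compact Lie algebras play in Lie theory. They were introduced by Crainic, Fernandes and Mart\'inez Torres \cite{CFM1}, \cite{CFM2}, who developed a detailed structure theory for them. For the class that corresponds to compact \emph{semisimple} Lie algebras, however, very few examples are known.

\medskip
Let $M$ be a connected Poisson manifold. Its Weinstein groupoid $\Sigma(M)$ consists of the cotangent paths modulo cotangent homotopy \cite{CF}. When it is smooth, it is the unique symplectic groupoid integrating $M$ whose source fibres are connected and simply connected. One says that $M$ is of \emph{strong s-proper type} if $\Sigma(M)$ is a Hausdorff Lie groupoid with proper source map. If $M$ is also compact, so that $\Sigma(M)$ is compact, then $M$ is of \emph{strong compact type}. We consider regular Poisson manifolds, those whose symplectic leaves all have the same dimension. Their basic invariant is given by the following result.

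\begin{thm}[\cite{CF}, \cite{CFM2}]\label{thm CFM}
Let $M$ be a regular Poisson manifold of strong s-proper type. Its leaves are compact and have finite fundamental group, and the leaf space $B$ is an orbifold. The kernels of the exponential maps of the isotropy groups of $\Sigma(M)$ define an integral affine structure $\Lambda\subset T^*B$. This lattice consists of the transverse derivatives of the symplectic areas of the $2$-spheres in the leaves.
\end{thm}

The converse is the realization problem for these manifolds (cf.\ \cite{CFM2}, \cite{Zw}).

\begin{prob}\label{prob}
Which compact integral affine manifolds, or orbifolds, are leaf spaces of Poisson manifolds of strong compact type?
\end{prob}

The word ``strong'' is essential. The zero Poisson structure on a closed integral affine manifold $B$ is integrated by the compact groupoid $T^*B/\Lambda$, but the source fibres of this groupoid are tori. In Problem \ref{prob} the lattice has to come from spheres in the leaves. One needs a family of closed symplectic manifolds with finite fundamental group, whose symplectic class moves affinely without the form ever degenerating, and whose monodromy reproduces the holonomy of $B$. The following cases are known.

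\begin{itemize}
\item \emph{A circle.} Mart\'inez Torres \cite{MT} found the first example that is not symplectic. It rests on Kotschick's free symplectic circle action with contractible orbits \cite{Ko}.
\item \emph{Strongly integral affine circles and $2$-tori}, that is, those with holonomy in $GL(n,\Z)\ltimes\Z^n$. These were realized by Zwaan \cite{Zw}.
\end{itemize}
We know of no other examples in the literature, apart from those derived from these by products and finite covers or quotients. In both constructions the leaves are K3 surfaces, and the family comes from the Torelli theorem. The leaves have constant volume, so the symplectic class moves in an isotropic subspace orthogonal to a positive class. Since the signature of a K3 surface is $(3,19)$, such a family has at most two parameters.

\medskip
In this paper we solve Problem \ref{prob} in all dimensions. One step, regluing away from the singular points, follows Casta\~no Bernard's study of singular Lagrangian $T^3$-fibrations \cite{CB}. To obtain a fibration with prescribed period lattice, he cuts a model along a hypersurface that misses the critical points, and glues it back by the time-one map of a closed $1$-form on the base. The form is added to the periods, while a neighbourhood of the critical points is left as it was.

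We apply this operation to a Lagrangian fibration on a torus, with a closed $1$-form that depends on a point of the universal cover of $B$. The symplectic class then moves affinely and the form never degenerates. The singular points that we keep away from are those of the quotient of the torus by $\pm1$. Resolving them makes the leaves simply connected, and does not interfere with the regluing.

\subsection{Statement of the main results}

Our orbifolds are connected, effective and of dimension $n\geq1$. An integral affine orbifold is developable \cite[Ch.~13]{Th}. It can therefore be written as $B=\tB/\Gamma$, where $\tB$ is a connected and simply connected manifold with a local diffeomorphism $x=(x_1,\dots,x_n):\tB\to\R^n$, and $\Gamma$ is a properly discontinuous group of diffeomorphisms of $\tB$ such that
\begin{equation}\label{eq holonomy}
x\circ\gamma=A_\gamma x+t_\gamma,\qquad A_\gamma\in GL(n,\Z),\quad t_\gamma\in\R^n .
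\end{equation}
The lattice is $\Lambda=\Z\,dx_1\oplus\dots\oplus\Z\,dx_n$. We assume neither that $B$ is complete nor that the vectors $t_\gamma$ are rational.

\begin{defi}\label{def finite}
Let $\Theta\subset\R$ be the subgroup generated by the entries of all the $t_\gamma$. We say that $B$ is \emph{of finite type} if $\Theta$ is finitely generated. We say that a regular Poisson manifold of strong s-proper type \emph{realizes} $B$ if its leaf space, with the structure of Theorem \ref{thm CFM}, is isomorphic to $B$.
\end{defi}

\begin{thm}\label{thm A}
Every compact integral affine orbifold is realized by a regular Poisson manifold $M$ of strong compact type with $\pi_1(M)\cong\Gamma$. If $B$ is a manifold, the leaves can be taken simply connected and of dimension $2(n+\operatorname{rank}\Theta+1)$.
\end{thm}

\begin{thm}\label{thm B}
An integral affine orbifold, compact or not, is realized by a regular Poisson manifold of strong s-proper type if and only if it is of finite type.
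\end{thm}

\section{Preliminaries}

We first recall how the Weinstein groupoid of a family of symplectic manifolds is read off from its periods. We then prepare two pieces of data on $\tB$ for the construction.

\begin{defi}\label{def family}
A \emph{symplectic family} over $\tB$ is a proper submersion $N\to\tB$ with connected fibres $S_b$, together with symplectic forms $\omega_b$ on the $S_b$ that depend smoothly on $b$. We regard $N$ as the regular Poisson manifold whose leaves are the $(S_b,\omega_b)$.

Since $\tB$ is simply connected, the groups $H_2(S_b;\Z)$ are canonically identified with one another. A class $\sigma$ thus has an \emph{area function}
\[
a_\sigma(b)=\int_\sigma\omega_b .
\]
The \emph{period lattice} of the family is the group of $1$-forms $da_\sigma$, where $\sigma$ runs over the classes represented by spheres.
\end{defi}

The next criterion is known (cf.\ \cite{CFM2}). We include its proof.

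\begin{prop}\label{prop groupoid}
Let $N\to\tB$ be a symplectic family with simply connected fibres and period lattice $\Lambda$. Then $N$ is of strong s-proper type, and the isotropy group of $\Sigma(N)$ at a point of $S_b$ is $T^*_b\tB/\Lambda_b$.
\end{prop}

\begin{proof}
Let $U\subset\tB$ be a small ball with centre $b_0$. Trivialize $N|_U=U\times S$, and subtract constants from the $x_i$ so that $x(b_0)=0$. By the Hurewicz theorem $H_2(S;\Z)=\pi_2(S)$. The hypothesis says that
\[
a_\sigma=a_\sigma(b_0)+\sum_ic_i(\sigma)\,x_i ,
\]
where $c=(c_1,\dots,c_n):H_2(S;\Z)\to\Z^n$ is a surjective homomorphism.

Let $P\to S$ be a principal bundle for $\mathbb T=\R^n/\Z^n$, with a connection $(\theta_1,\dots,\theta_n)$ such that $d\theta_i$ represents $c_i$. In the exact sequence
\[
\pi_2(S)\longrightarrow\Z^n\longrightarrow\pi_1(P)\longrightarrow\pi_1(S)=1
\]
the first map is $\pm c$. Hence $P$ is compact, connected and simply connected.

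The closed form $\omega_b-\omega_{b_0}-\sum x_i(b)\,d\theta_i$ on $S$ has no periods. By Hodge theory it equals $d\mu_b$ for a smooth family of $1$-forms $\mu_b$ on $S$. On $X=U\times P$ put
\[
\Omega=\omega_{b_0}+d\Big(\sum_ix_i\theta_i+\mu\Big).
\]
This form is closed and $\mathbb T$-invariant. Its restriction to $\{b\}\times P$ is the pull-back of $\omega_b$, and the generators $\xi_i$ of the action satisfy $\iota(\xi_i)\Omega=-dx_i$.

Suppose that $w$ lies in the kernel of $\Omega$. Then $dx_i(w)=0$ for all $i$, so $w$ is tangent to some $\{b\}\times P$. As $\omega_b$ is non-degenerate, $w=\sum k_i\xi_i$. Then $\sum k_i\,dx_i=0$, so $w=0$. Thus $(X,\Omega)$ is a free Hamiltonian $\mathbb T$-space with moment map $x$. Its reduced spaces are the $(S,\omega_b)$, so $X/\mathbb T=N|_U$ as Poisson manifolds.

The Poisson quotient of a free Hamiltonian space is integrated by the symplectic reduction of the pair groupoid (cf.\ \cite{MW}, \cite{CFM1}). Here this is
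\[
\mathcal G_U=(X\times_UX)/\mathbb T\ \rightrightarrows\ N|_U .
\]
Its source fibres are copies of $P$, and therefore $\mathcal G_U=\Sigma(N|_U)$. Its isotropy groups are copies of $\mathbb T$, and the exponential of $\sum k_i\,dx_i$ is trivial exactly when all $k_i$ are integers.

Cotangent paths and cotangent homotopies stay within a leaf. So $\Sigma(N|_U)$ is the open part of $\Sigma(N)$ lying over $U$. The smooth structures on these open sets agree on overlaps, by uniqueness of the source-simply connected integration. Hence $\Sigma(N)$ is a Lie groupoid, and it is a locally trivial bundle over $\tB$ with compact fibre $(P\times P)/\mathbb T$. In particular it is Hausdorff and its source map is proper.
\end{proof}

\begin{defi}\label{def actions}
A \emph{lattice of actions} for $B$ is a finitely generated $\Gamma$-invariant subgroup $L\subset C^\infty(\tB)$ such that $dL=\Lambda$. Here $\Gamma$ acts by $\gamma f=f\circ\gamma^{-1}$.
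\end{defi}

\begin{lem}\label{lem actions}
The orbifold $B$ is of finite type if and only if it has a lattice of actions. In that case there is one of rank $n+\operatorname{rank}\Theta$. If $\Gamma$ is finitely generated, and in particular if $B$ is compact, then $B$ is of finite type.
\end{lem}

\begin{proof}
If $\Theta$ is finitely generated, then (\ref{eq holonomy}) shows that $\Z x_1\oplus\dots\oplus\Z x_n\oplus\Theta$ is a lattice of actions.

Conversely, let $L$ be a lattice of actions. Choose $e\in\R^n$ so that each $x_i+e_i$ lies in $L$. The entries of
\[
(x+e)\circ\gamma-A_\gamma(x+e)=t_\gamma+e-A_\gamma e
\]
are constant functions in $L$. So $\Theta$ is contained in the finitely generated group $(L\cap\R)+\sum\Z e_i$.

Finally, $t_{\gamma\gamma'}=A_\gamma t_{\gamma'}+t_\gamma$ and $t_{\gamma^{-1}}=-A_\gamma^{-1}t_\gamma$. Hence $\Theta$ is generated by the entries of the $t_\gamma$ for $\gamma$ in any generating set of $\Gamma$.
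\end{proof}

From now until \S\ref{sec class} we fix a lattice of actions $L$. It is free abelian of some rank $m\geq1$. We put $V=L\otimes\R$ and write $L^*\subset V^*$ for the dual lattice.

We need metrics on $V$ for which neither $L$ nor $L^*$ has short vectors. A Euclidean metric on $V$ is \emph{well-rounded} if the shortest non-zero vectors of $L$ have length $1$ and span $V$.

\begin{thm}[Ash \cite{Ash}]\label{thm Ash}
There is a continuous $GL(L)$-equivariant retraction of the space of Euclidean metrics on $V$ onto the subspace of well-rounded metrics.
\end{thm}

\begin{lem}\label{lem metric}
There is a smooth $\Gamma$-equivariant family $g_b$, $b\in\tB$, of Euclidean metrics on $V$ with the following property. Every non-zero vector of $L$ has $g_b$-length greater than $\frac12$, and the same holds for $L^*$ in the dual metric $g_b^*$.
\end{lem}

\begin{proof}
The action of $\Gamma$ on $\tB$ is proper and the space of metrics is convex, so there is some continuous equivariant family. Composing it with the retraction of Theorem \ref{thm Ash}, we obtain a continuous equivariant family $h_b$ of well-rounded metrics.

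A non-zero $\xi\in L^*$ takes a non-zero integer value on some vector of $L$ of $h_b$-length $1$, because these vectors span $V$. So $\xi$ has length at least $1$ in the dual metric.

It remains to smooth the family. Each $b_0$ has a neighbourhood which is invariant under its stabilizer, is disjoint from its other translates, and on which $\frac12h_b\leq h_{b_0}\leq2h_b$. The metric $h_{b_0}$ is invariant under that stabilizer. We patch these constant families and their translates with a $\Gamma$-invariant partition of unity. The result is a smooth equivariant family $g_b$ with $\frac12h_b\leq g_b\leq2h_b$. The dual metrics satisfy the same inequalities, so all the lengths in question are at least $1/\sqrt2$.
\end{proof}

\section{The family $\mathcal T(L)$}

We begin with a family of tori. It has the right periods, but its fibres have infinite fundamental group.

\begin{constr}\label{constr torus}
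Let
\[
T=V/L\times V^*/L^*\times\R/\Z\times\R/\Z .
\]
A basis $f_1,\dots,f_m$ of $L$ gives coordinates $p_j\in\R/\Z$ on the first factor and dual coordinates $q_j\in\R/\Z$ on the second. We call the last two coordinates $s$ and $t$. The group $\Gamma$ acts linearly on the first two factors and trivially on the others. It preserves the symplectic form
\[
\omega_{\rm st}=\sum_jdp_j\wedge dq_j+ds\wedge dt .
\]
The projection $(p,s):T\to V/L\times\R/\Z$ is a Lagrangian fibration.

For $b\in\tB$, evaluation $f\mapsto f(b)$ extends from $L$ to a linear form on $V$. We regard it as a closed $1$-form on the base of this fibration:
\[
\alpha_b=\sum_jf_j(b)\,dp_j .
\]
Choose an even function $\chi\in C^\infty(\R/\Z)$ supported in $\frac18<|s|<\frac38$, with $\int_{1/8}^{3/8}\chi\,ds=1$. Define
\begin{equation}\label{eq omega}
\omega_b=\omega_{\rm st}+\chi(s)\,ds\wedge\alpha_b .
\end{equation}
We write $\mathcal T(L)$ for $\tB\times T$ with these forms on its fibres.
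\end{constr}

\begin{prop}\label{prop torus}
$\mathcal T(L)$ is a symplectic family. The diagonal action of $\Gamma$ and the involution $-1$ of $T$ are commuting automorphisms of it. The forms $\omega_b$ and $\omega_{\rm st}$ agree on the two slabs $|s|\leq\frac18$ and $|s-\frac12|\leq\frac18$.
\end{prop}

\begin{proof}
The form $\omega_b$ is closed. Writing it as $\sum dp_j\wedge dq_j+ds\wedge(dt+\chi\alpha_b)$, we see that $\omega_b^{m+1}=\omega_{\rm st}^{m+1}$. So it is symplectic for every $b$.

For $f\in L$ we have $(\gamma f)(\gamma b)=f(b)$. This says that $\gamma^*\alpha_{\gamma b}=\alpha_b$, and hence $\gamma^*\omega_{\gamma b}=\omega_b$. The involution changes the signs of both $ds$ and $\alpha_b$, and it preserves $\chi$. The last statement follows from the choice of the support of $\chi$.
\end{proof}

\begin{rem}\label{rem reglue}
Formula (\ref{eq omega}) is the regluing of \cite{CB}. On $\frac18\leq s\leq\frac38$, the substitution
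\[
q_j\longmapsto q_j-f_j(b)\int_{1/8}^s\chi
\]
pulls $\omega_{\rm st}$ back to $\omega_b$. So $(T,\omega_b)$ is obtained from $(T,\omega_{\rm st})$ by cutting along the hypersurfaces $s=\pm\frac14$, and gluing back by the time-one map of the symplectic vector field dual to $\pm\alpha_b$.
\end{rem}

\section{The family $\mathcal K(L)$}

We now divide the fibres of $\mathcal T(L)$ by $\pm1$ and resolve the singular points. This is Kummer's construction in complex dimension $m+1$.

\subsection{The topological fibre}

The tangent spaces of $T$ are copies of $V\oplus V^*\oplus\R^2$. For $b\in\tB$, we give this space the metric $g_b\oplus g_b^*\oplus(ds^2+dt^2)$, with $g_b$ as in Lemma \ref{lem metric}. This metric is compatible with $\omega_{\rm st}$. It therefore defines a Hermitian structure which depends smoothly and $\Gamma$-equivariantly on $b$.

The fixed points of $-1$ are the points of order at most two in $T$, and they have $s=0$ or $s=\frac12$. By Lemma \ref{lem metric}, any two distinct lifts of fixed points to $V\oplus V^*\oplus\R^2$ are more than $\frac14$ apart. So the closed balls of radius $\frac1{10}$ about the fixed points are embedded and pairwise disjoint. They lie in the interior of the two slabs of Proposition \ref{prop torus}. Hence each of them, with the form $\omega_b$, is a standard ball in $\C^{m+1}$.

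\begin{constr}\label{constr Kummer}
Put $r=\frac1{20}$. Let $T_b^\circ$ be the complement in $T$ of the open balls of radius $r$ about the fixed points. The involution acts freely on $T^\circ_b$, and $T_b^\circ/\pm1$ is a compact manifold whose boundary components are copies of $\R P^{2m+1}$. Let $K_b$ be the space obtained from it by collapsing each boundary component along the Hopf fibration $\R P^{2m+1}\to\C P^m$.

The coordinate $s$ divides $K_b$ into three pieces:
\begin{itemize}
\item the \emph{ends} $E_0$ and $E_{1/2}$, which are the images of the two slabs;
\item the \emph{neck}, which is the image of $\frac18\leq|s|\leq\frac38$.
\end{itemize}
The involution exchanges the two components of $\frac18\leq|s|\leq\frac38$. So the neck is $[\frac18,\frac38]\times T^{2m+1}$, with coordinates $(s,p,q,t)$.
\end{constr}

That Kummer manifolds are simply connected is due to Spanier \cite{Sp}. We need the same fact for each end.

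\begin{lem}\label{lem simply}
The spaces $E_0$, $E_{1/2}$ and $K_b$ are connected and simply connected.
\end{lem}

\begin{proof}
Consider $E_0$ before its boundary spheres are collapsed. It is the quotient of
\[
W=\big(\R^{2m+1}\times[-\tfrac18,\tfrac18]\big)\setminus\{\text{open balls of radius $r$ about the points of }\tfrac12\Z^{2m+1}\times\{0\}\}
\]
by the free action of the group $D$ of maps $z\mapsto\lambda\pm z$, with $\lambda\in\Z^{2m+1}\times\{0\}$. Since $2m+2\geq4$, the space $W$ is connected and simply connected. The fundamental group of the quotient is therefore $D$.

The group $D$ is generated by the point reflections $z\mapsto\lambda-z$. Up to conjugacy, such a reflection is represented by half of a Hopf circle on the sphere about $\lambda/2$. This loop is a fibre of $\R P^{2m+1}\to\C P^m$, and it is collapsed in $E_0$. As $\C P^m$ is simply connected, van Kampen's theorem gives $\pi_1(E_0)=1$.

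Translation by $\frac12$ in $s$ identifies $E_{1/2}$ with $E_0$. Finally, $K_b$ consists of the two ends joined by a cylinder over the connected manifold $T^{2m+1}$. A second application of van Kampen's theorem gives $\pi_1(K_b)=1$.
\end{proof}

\subsection{The symplectic structure}

\begin{prop}\label{prop Kummer}
The spaces $K_b$ are the fibres of a symplectic family $\mathcal K(L)\to\tB$. Away from the copies of $\C P^m$, its forms are those induced by (\ref{eq omega}). The group $\Gamma$ acts on this family by automorphisms covering its action on $\tB$.
\end{prop}

\begin{proof}
The circle $U(1)/\pm1$ acts freely and in a Hamiltonian fashion on $(\C^{m+1}\setminus0)/\pm1$. Consider the symplectic cut \cite{Le} of this manifold at $|z|=r$, retaining the part $|z|\geq r$. It is a smooth symplectic manifold $Y_r$, the union of $\{|z|>r\}/\pm1$ and a copy of $\C P^m$. The group $U(m+1)$ acts on $Y_r$ by symplectomorphisms. Let $Y_r'\subset Y_r$ be the invariant open subset where $|z|<\frac1{10}$.

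For each fixed point, the tangent spaces to $T$ at that point form a Hermitian vector bundle over $\tB$. Form the bundle with fibre $Y'_r$ associated with its unitary frames. Outside the copies of $\C P^m$, the linear exponential map identifies this bundle with the shells $\{r<|z|<\frac1{10}\}/\pm1$ about the fixed point. The identification is fibrewise symplectic, because $\omega_b=\omega_{\rm st}$ on these shells.

Gluing these bundles to the union of the interiors of the $T_b^\circ/\pm1$ gives a smooth manifold with a proper submersion to $\tB$. Its fibres are the $K_b$, and they carry a smooth family of symplectic forms.

An element $\gamma\in\Gamma$ permutes the fixed points, and it carries the Hermitian structure at $b$ to the one at $\gamma b$. Its action on $\mathcal T(L)$ therefore induces an automorphism of $\mathcal K(L)$.
\end{proof}

We continue to write $\omega_b$ for the form on $K_b$.

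\subsection{The period lattice}

\begin{thm}\label{thm periods}
The period lattice of $\mathcal K(L)$ is $\Lambda$.
\end{thm}

\begin{proof}
The forms $\beta_j=\chi(s)\,ds\wedge dp_j$ descend to closed $2$-forms on $K_b$ supported in the interior of the neck. We have
\begin{equation}\label{eq split}
\omega_b=\omega_b^0+\sum_jf_j(b)\,\beta_j ,
\end{equation}
where $\omega_b^0$ is the form obtained by applying the same cut to $\omega_{\rm st}$.

We first show that the periods of $\omega_b^0$ do not depend on $b$. The manifold $K_b$ is the union of a copy of $T^\circ_b/\pm1$ and of disc bundles over the copies of $\C P^m$, and these pieces meet along copies of $\R P^{2m+1}$. Since $H_1(\R P^{2m+1};\Q)=0$, the Mayer--Vietoris sequence and the transfer show that $H_2(K_b;\Q)$ is spanned by the following classes:
\begin{itemize}
\item the images of integral cycles in the interior of $T_b^\circ$, on which $\omega^0_b$ has integer periods;
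\item the lines in the copies of $\C P^m$, each of which has area $\pi r^2$.
\end{itemize}
So for any $\sigma\in H_2(K_b;\Z)$, the continuous function $b\mapsto\int_\sigma\omega_b^0$ takes its values in the countable set $\Q+\Q\pi$. It is therefore constant.

Next, $\chi$ has integral $1$ across the neck. Hence $\beta_j$ is, up to sign, Poincar\'e dual to the closed cooriented submanifold $\{s=\frac14,\ p_j=0\}$. So $k_j(\sigma)=\int_\sigma\beta_j$ is an integer, and by continuity it does not depend on $b$. Equation (\ref{eq split}) now gives
\begin{equation}\label{eq da}
da_\sigma=\sum_jk_j(\sigma)\,df_j\in dL=\Lambda .
\end{equation}

It remains to see that each $df_i$ occurs. In the neck, take the cylinder on which $s$ runs over $[\frac18,\frac38]$, the coordinate $p_i$ runs over $\R/\Z$, and all other coordinates vanish. Its boundary circles lie in $E_0$ and in $E_{1/2}$. By Lemma \ref{lem simply} they bound discs in these ends, where all the $\beta_j$ vanish. The cylinder and the two discs form a sphere $\sigma_i$. With a suitable orientation it satisfies $k_j(\sigma_i)=\delta_{ij}$, and then $da_{\sigma_i}=df_i$ by (\ref{eq da}). The forms $df_i$ generate $\Lambda$.
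\end{proof}

\section{The classification}\label{sec class}

If $\Gamma$ acts freely on $\tB$, the Poisson manifold we want is $\mathcal K(L)/\Gamma$. In general we make the action free by adding a factor to the leaves. We use the following result.

\begin{thm}[Serre \cite{Se}]\label{thm Serre}
Every finite group acts freely and holomorphically on some simply connected smooth complex projective surface.
\end{thm}

\begin{prop}\label{prop suff}
If $B$ has a lattice of actions $L$, then $B$ is realized by a regular Poisson manifold $M$ of strong s-proper type with $\pi_1(M)\cong\Gamma$. If $B$ is compact, so is $M$. If $B$ is a manifold, the leaves can be taken to be the $K_b$.
\end{prop}

\begin{proof}
Let $G$ be the image of $\Gamma$ in the finite group $GL(L/3L)$, and let $\Gamma_0$ be the kernel of $\Gamma\to G$. We claim that $\Gamma_0$ acts freely on $\tB$.

Suppose that $\gamma\in\Gamma_0$ fixes a point. Then $\gamma$ has finite order. By Minkowski's lemma, an integer matrix of finite order which is congruent to the identity modulo $3$ is the identity. So $\gamma$ acts trivially on $L$, and hence $x\circ\gamma=x$. As $x$ is a local diffeomorphism, the fixed set of $\gamma$ is open as well as closed. Thus $\gamma=1$.

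If $B$ is a manifold, let $Y$ be a point. Otherwise let $Y$ be a surface with a free $G$-action as in Theorem \ref{thm Serre}, with a K\"ahler form made $G$-invariant by averaging. In both cases
\[
N=\mathcal K(L)\times Y\longrightarrow\tB
\]
is a symplectic family with simply connected fibres, by Lemma \ref{lem simply}. The spheres in $Y$ have constant area, so Theorem \ref{thm periods} shows that the period lattice of $N$ is $\Lambda$. Proposition \ref{prop groupoid} therefore applies to $N$.

The diagonal action of $\Gamma$ on $N$ is by Poisson diffeomorphisms. It is properly discontinuous, since it is so on $\tB$. It is also free. This is clear when $B$ is a manifold. Otherwise, an element fixing a point of $N$ fixes a point of $Y$, so it lies in $\Gamma_0$; it also fixes a point of $\tB$, so it is trivial. We put
\[
M=N/\Gamma .
\]
This is a regular Poisson manifold, and it is compact when $B$ is compact. Both $\tB$ and the fibres of $N$ are simply connected, so $N$ is simply connected and $\pi_1(M)\cong\Gamma$. The leaves of $M$ are the quotients $(K_b\times Y)/\Gamma_b$, where $\Gamma_b$ is the stabilizer of $b$. The holonomy group of such a leaf is $\Gamma_b$, with its given action near $b\in\tB$. Hence the leaf space of $M$ is the orbifold $\tB/\Gamma=B$.

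Cotangent paths and their homotopies lift uniquely along the Poisson covering $N\to M$ once an initial point is chosen. So $\Sigma(M)=\Sigma(N)/\Gamma$. The source map $\Sigma(N)\to N$ is equivariant, and thus $\Gamma$ acts freely and properly discontinuously on $\Sigma(N)$. It follows that $\Sigma(M)$ is a Hausdorff Lie groupoid. Its source map is locally isomorphic to that of $\Sigma(N)$ over the base, and so it is proper.

Finally, the isotropy groups of $\Sigma(N)$ map isomorphically onto the identity components of those of $\Sigma(M)$. By Proposition \ref{prop groupoid}, the induced lattice on $B$ is $\Lambda$.
\end{proof}

\begin{prop}\label{prop nec}
If $B$ is realized by a regular Poisson manifold $M$ of strong s-proper type, then $B$ has a lattice of actions.
\end{prop}

\begin{proof}
By Theorem \ref{thm CFM}, the leaves of $M$ are compact and have finite holonomy. By Reeb stability, the projection $M\to B$ is locally of the form $(S\times U)/H\to U/H$. Here $U/H$ is an orbifold chart, and the finite group $H$ acts freely on the closed connected manifold $S$.

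Pulling this projection back along the orbifold covering $\tB\to B$, we obtain a $\Gamma$-covering $N\to M$ and a $\Gamma$-equivariant symplectic family $N\to\tB$. Its fibres are finite covers of the leaves of $M$.

Let $L$ be the group of area functions $a_\sigma$ of the spherical classes of this family. It is finitely generated, because the second homology of a closed manifold is. It is $\Gamma$-invariant, because $\Gamma$ acts by automorphisms of the family. Spheres in a leaf lift to its covers, so the last statement of Theorem \ref{thm CFM} gives $dL=\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm A} and \ref{thm B}]
Theorem \ref{thm B} follows from Propositions \ref{prop suff} and \ref{prop nec} together with Lemma \ref{lem actions}.

If $B$ is compact, Lemma \ref{lem actions} provides a lattice of actions of rank $m=n+\operatorname{rank}\Theta$. The manifold $M$ of Proposition \ref{prop suff} is then compact, and hence of strong compact type. When $B$ is a manifold, its leaves are the simply connected manifolds $K_b$, of dimension $2m+2$.
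\end{proof}

\begin{ex}
Theorem \ref{thm A} applies to all integral affine $2$-tori and Klein bottles, whether or not the translations in their holonomy are rational. It applies to the interval $\R/(\Z\rtimes\{\pm1\})$ and to the sphere $T^2/\pm1$. It also applies to the mapping torus of a hyperbolic element of $SL(2,\Z)$. The last case gives a Poisson manifold of strong compact type whose fundamental group is solvable of exponential growth.
\end{ex}

\begin{ex}
The condition in Theorem \ref{thm B} can fail. Choose rationally independent numbers $\theta_k\in(1,2)$, for $k\geq1$. Slit $\R^2$ along the segments $I_k=[2k,2k+1]\times\{0\}$ and $I_k+(0,\theta_k)$, and delete their endpoints. Within each pair, glue the upper edge of either slit to the lower edge of the other by a translation. The result is an integral affine surface whose holonomy contains all the translations by $(0,\theta_k)$. It is not of finite type, so no regular Poisson manifold of strong s-proper type realizes it.
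\end{ex}

The Markus conjecture predicts, in particular, that closed integral affine manifolds are complete. Theorem \ref{thm A} shows that leaf spaces are not an easier case of this conjecture.

\begin{cor}
All closed integral affine manifolds are complete if and only if the leaf space of every regular Poisson manifold of strong compact type with simply connected leaves is complete. \qed
\end{cor}

\begin{rem}
Two further questions are not addressed here. We have not tried to minimize the dimension of the leaves; for a circle, the construction of \cite{MT} gives smaller leaves than ours. We also do not determine which symplectic gerbes over $B$, in the sense of \cite{CFM2}, come from Poisson manifolds of strong compact type.
\end{rem}

\subsection{Acknowledgements}
The prescription of periods by regluing appears in \cite{CB}; for focus-focus fibres in dimension four it also appears in \cite{VN}. The plan of building an equivariant symplectic family over $\tB$ and then dividing by $\Gamma$ is that of \cite{Ko}, \cite{MT}, \cite{CFM2} and \cite{Zw}. What is new here is the family $\mathcal K(L)$, which replaces the K3 surfaces of those papers, and the classification that follows from it.

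\end{document}
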